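\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\aut}{\mathfrak{aut}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
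\numberwithin{equation}{section}

\begin{document}

\title{The holomorphic equivalence problem for tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the holomorphic equivalence problem for Kobayashi hyperbolic tube domains and for pseudoconvex tube domains in $\CC^n$, for all $n$. Holomorphic equivalence is generated by affine maps and by one explicit substitution, which unfolds a strip into a half-plane. The same holds for the global CR-equivalence of tube manifolds of any codimension and Levi signature, provided that the symmetry algebra is finite-dimensional and the bases are not ruled by straight lines. The last condition cannot be omitted. We also show that every nondegenerate tube over a cone is locally affinely rigid, which extends Isaev's theorem on the light cone to all cones.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

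By a {\it base} we mean a connected, locally closed, smooth submanifold $S\subset\RR^n$. Open sets are allowed. The {\it tube} over $S$ is
$$
T_S:=\RR^n+iS\subset\CC^n,
$$
and we write $z=x+iy$ for the coordinates in $\CC^n$. Two tubes are {\it affinely equivalent} if one is carried onto the other by a map
\begin{equation}\label{aff}
z\mapsto Az+b,\qquad A\in\GL_n(\RR),\quad b\in\CC^n.
\end{equation}
This amounts to affine equivalence of the bases. They are {\it CR-equivalent} if there is a smooth CR-diffeomorphism between them, which for domains means a biholomorphism. The first relation implies the second. The central problem about tubes concerns the converse (cf.\ the introduction to \cite{I2}):

\medskip
\noindent$(*)$ To what extent does the complex or CR-structure of a tube determine its base?
\medskip

For domains, $(*)$ is known as the holomorphic equivalence problem. It was settled for convex cones by Matsushima \cite{Ma}, for bounded bases by Shimizu \cite{Sh1} after work of Yang \cite{Y}, and in $\CC^2$ by Kruzhilin and Soldatkin \cite{KS1}, \cite{KS2}. For convex bases containing no line, Shimizu determined the non-polynomial infinitesimal automorphisms \cite{Sh2} and obtained partial results on the polynomial ones \cite{Sh3}, \cite{Sh4}. To our knowledge, the problem has remained open for $n\ge3$, even for convex bases.

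For real submanifolds, most work concerns the tubes that are locally equivalent to a given model. Spherical tube hypersurfaces were classified in the definite case in \cite{DY}. In general they are governed by Artinian Gorenstein algebras (see \cite{FK3}, \cite{I1}). Fels and Kaup related tube realizations to abelian subalgebras of the symmetry algebra \cite{FK2}, and proved affine rigidity for tubes over cones that have only affine infinitesimal automorphisms \cite{FK1}. Isaev \cite{I2} proved it for the tube over the light cone in $\RR^3$, which has non-affine ones, by computing the curvature of the parallelism from \cite{IZ}.

Our main result answers the global form of $(*)$ without reference to any model. We first describe the one non-affine equivalence that occurs. Write $y=(y_1,y'')\in\RR\times\RR^{n-1}$. For a base $S_0\subset\RR^{n-1}$ and a vector $m\in\RR^{n-1}$, put
\begin{align}
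S&=\{y\mid 0<y_1<\pi,\ y''-m\log\sin y_1\in S_0\},\label{strip}\\
\tilde S&=\{y\mid y_1>0,\ y''-m\log y_1\in S_0\}.\label{half}
\end{align}
The map
\begin{equation}\label{unfold}
(z_1,z'')\mapsto(e^{z_1},\,z''+imz_1)
\end{equation}
is biholomorphic on $\{0<y_1<\pi\}$ and takes $T_S$ onto $T_{\tilde S}$. We say that a base {\it splits off a strip}, respectively {\it a half-line}, if it has the form \eqref{strip}, respectively \eqref{half}, in some affine coordinates. The passage from $S$ to $\tilde S$ is called an {\it unfolding}. A base is {\it reduced} if it does not split off a strip. After at most $n$ unfoldings any base becomes reduced (Lemma \ref{moves}), and the result is called a {\it reduction} of it.

A base $S$ is {\it unruled} if some connected open subset of $S$ lies in no affine hyperplane and meets no complete straight line contained in $S$. For example, a base that lies in no hyperplane and contains no line is unruled. Finally, let $\fg(T_S)$ be the Lie algebra generated by the complete infinitesimal CR-automorphisms of $T_S$. It is finite-dimensional if $T_S$ is a Kobayashi hyperbolic domain, and also if $T_S$ is finitely nondegenerate and of finite type at one point.

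\begin{theorem}\label{main}
Let $S,S'\subset\RR^n$ be unruled bases with $\dim\fg(T_S)<\infty$. Then $T_S$ and $T_{S'}$ are CR-equivalent if and only if the reductions of $S$ and $S'$ are affinely equivalent.
\end{theorem}

In particular, the reduction of such a base is unique up to affine equivalence. Nothing is assumed about the codimension or about the rank and signature of the Levi form. In the most important cases no assumption on $S'$ is needed either.

\begin{corollary}\label{cor}
Let $T_S$ be a Kobayashi hyperbolic tube domain, or a pseudoconvex tube domain, or any tube that contains no nonconstant entire curve and has $\dim\fg(T_S)<\infty$. Then:
\begin{enumerate}
\item[(i)] a tube $T_{S'}\subset\CC^n$ is CR-equivalent to $T_S$ if and only if the reductions of $S$ and $S'$ are affinely equivalent;
\item[(ii)] all such tubes are affinely equivalent to $T_S$ if and only if $S$ splits off neither a strip nor a half-line.
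\end{enumerate}
\end{corollary}

Theorem \ref{main} fails for ruled bases. The polynomial automorphism
$$
z\mapsto\bigl(z_1,\ z_2+\tfrac{3i}{2}z_1^2,\ z_3+\tfrac12z_1^3\bigr)
$$
takes the tube over $y_3=y_1y_2$ onto the tube over $y_3=y_1y_2+y_1^3$. Both surfaces are reduced, and they are not affinely equivalent.

Our second result is local and allows rulings. Denote by $\aut(M,p)$ the Lie algebra of germs at $p$ of infinitesimal CR-automorphisms of $M$. A germ of a tube is {\it affinely rigid} if every germ of a tube in $\CC^n$ that is CR-equivalent to it is also its image under a map \eqref{aff}.

\begin{theorem}\label{cones}
Let $S$ be a piece of a cone, i.e.\ a base tangent to the Euler vector field. If $\dim\aut(T_S,p)<\infty$, then the germ $(T_S,p)$ is affinely rigid.
\end{theorem}

For a real-analytic cone, the hypothesis holds at every point unless the cone lies in a hyperplane or is a cylinder. Thus two such germs of cones are linearly equivalent as soon as the tubes over them are CR-equivalent. For the light cone, Theorem \ref{cones} together with the flatness criterion of \cite{IZ} gives the main theorem of \cite{I2}, with no curvature computation. It applies equally to the homogeneous 3-nondegenerate hypersurface in $\CC^4$ studied in \cite{KrS}. We deduce it from a stronger statement, Theorem \ref{local}, which also says exactly when all local CR-equivalences are affine.

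Section \ref{prelim} contains preliminaries. In Section \ref{reduction} we show that the symmetry algebra of a reduced tube consists of polynomial vector fields. Theorem \ref{main} is proved in Section \ref{global} and Theorem \ref{cones} in Section \ref{localproof}.

The key step is Proposition \ref{nilradical}: the translations lie in the nilradical of the algebra of symmetries with constant divergence. This confines two competing tube structures to a two-step nilpotent algebra, where they can be compared explicitly. Several other ingredients have precedents. The use of abelian subalgebras comes from \cite{FK2}. Strips appear as the exceptional case in \cite{Sh1}, \cite{Sh2}, \cite{KS1}, and Proposition \ref{poly} extends the structure theorem of \cite{Sh2} beyond convex domains. The quadratic fields of Section \ref{localproof} are related to \cite{Sh3}, and the prolongation argument there is close in spirit to \cite{FH}.

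\section{Preliminaries}\label{prelim}

Let $M=T_S$. Its complex tangent space at $x+iy$ is $T_yS\otimes\CC$. The differential of a smooth CR-function $f$ extends uniquely to a complex linear form on $\CC^n$, with coefficients $\partial f/\partial x_j$. Hence
\begin{equation}\label{const}
\text{a CR-function independent of $x$ is locally constant.}
\end{equation}

We regard an infinitesimal CR-automorphism as a map $\xi:M\to\CC^n$. Its components are CR-functions. A holomorphic vector field $\xi$ is an infinitesimal CR-automorphism exactly when $\Im\xi(x+iy)\in T_yS$ on $M$. For such fields $[\xi,\eta]=D\eta\cdot\xi-D\xi\cdot\eta$ and $\dv\xi=\tr D\xi$. We write $\fa\simeq\RR^n$ for the algebra of real constant fields and $\partial_e$ for the derivative along $e\in\fa$.

The map $z\mapsto-\bar z$ preserves $M$ and induces an involution of $\fg(M)$, given by
$$
(\tau\xi)(z)=-\overline{\xi(-\bar z)}.
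$$
A field is {\it even} if $\tau\xi=\xi$ and {\it odd} if $\tau\xi=-\xi$. A polynomial field is odd exactly when its terms of even degree are real and its terms of odd degree are imaginary.

Let $\fg$ be a finite-dimensional Lie algebra of infinitesimal CR-automorphisms of $M$, or of a germ of $M$, with $\fa\subset\fg$. Its {\it weights} are the joint eigenvalues of the operators $\partial_e$ on $\fg\otimes\CC$. They are complex linear forms $\lambda$ on $\CC^n$, and we put $\bar\lambda(z):=\overline{\lambda(\bar z)}$.

\begin{lemma}\label{exp}
Every element of $\fg$ is the restriction of an entire field $\sum e^{\lambda(z)}p_\lambda(z)$, where $\lambda$ runs over the weights and the $p_\lambda$ are polynomial fields. For every weight $\lambda$ there are $u,v\in\CC^n$, not both zero, such that
\begin{equation}\label{xic}
\xi_c:=c\,e^{\lambda(z)}v+\bar c\,e^{\bar\lambda(z)}u\in\fg\qquad\text{for all }c\in\CC.
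\end{equation}
\end{lemma}

\begin{proof}
A generalized eigenvector of weight $\lambda$ defines a CR-map $\xi:M\to\CC^n$. All sufficiently high $x$-derivatives of $e^{-\lambda}\xi$ vanish, so $e^{-\lambda}\xi$ is a polynomial in $z$ by \eqref{const} and induction. If $\xi'\otimes1+\xi''\otimes i$ is an eigenvector, then $\xi'+i\xi''=2e^{\lambda}v$ and $\xi'-i\xi''=2e^{\bar\lambda}u$ for some constants $u,v$. Then $\xi_c=(\Re c)\xi'-(\Im c)\xi''$.
\end{proof}

Let $F:M\to M'$ be a CR-diffeomorphism of tubes, or of germs of tubes. Put $\xi_j:=F^{-1}_*(\partial/\partial x_j)$, and assume that these commuting fields lie in $\fg$. Let $\fa'$ be their real span and $P(z)$ the matrix with columns $\xi_j(z)$.

\begin{lemma}\label{frame}
The matrix $P$ is invertible on $M$. Near each point of $M$ the map $F$ extends to a biholomorphism with $DF=P^{-1}$.
\end{lemma}

\begin{proof}
The complex linear extension of $dF$ takes the $\xi_j$ to the standard basis, so it equals $P^{-1}$. As the $\xi_j$ commute, there is a local biholomorphism with differential $P^{-1}$. By \eqref{const} it differs from $F$ by a constant.
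\end{proof}

We now recall why the algebras in Section \ref{intro} are finite-dimensional. The automorphism group of a hyperbolic domain is a Lie group \cite{Ko}. If $M$ is finitely nondegenerate and of finite type at $p$ (see \cite{BER} for these notions), then germs at $p$ of smooth CR-diffeomorphisms are determined by a finite jet \cite{KZ}. Hence $\dim\aut(M,p)<\infty$. In this case $S$ lies in no hyperplane, so $M$ is a single CR-orbit. CR-functions on $M$ then have the unique continuation property \cite{T}, and $\fg(M)$ embeds in $\aut(M,p)$.

If $S$ is real-analytic, lies in no hyperplane and has no nonzero constant tangent field, such points $p$ are dense (see \cite{BER}, \cite{FK1}). By Lemma \ref{exp} and unique continuation, each germ of an infinitesimal automorphism is then an entire field tangent to all of $M$. So $\aut(M,q)$ is finite-dimensional for every $q\in M$.

Finally, if $\dim\fg(M)<\infty$, all elements of $\fg(M)$ are complete by a theorem of Palais \cite{P}. Inner automorphisms of $\fg(M)$ are therefore induced by CR-automorphisms of $M$.

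We shall also use some standard Lie theory. Let $\fl$ be a finite-dimensional real Lie algebra with nilradical $\fn$ and Levi subalgebra $\fs$. We call a subalgebra {\it nil} if all its elements are $\ad$-nilpotent on $\fl$.

\begin{enumerate}
\item[(L1)] The $\ad$-nilpotent elements of $\fl$ are the sums of a nilpotent element of $\fs$ and an element of $\fn$. Indeed, on the sum of the composition factors of the adjoint representation, the radical acts with kernel $\fn$ by semisimple operators commuting with $\fs$.
\item[(L2)] Every nil subalgebra of $\fs$ is conjugate, by an inner automorphism, into the nilradical of a fixed minimal parabolic subalgebra \cite{BT}.
\item[(L3)] Every involution of $\fl$ preserves some Levi subalgebra \cite{Mo}.
\item[(L4)] If a nil subalgebra $\fv\subset\fs$ coincides with the ideal of nilpotent elements in the radical of its normalizer, then this normalizer is parabolic \cite[VIII, \S10]{Bo}. The associated grading element $E\in\fs$ is unique modulo $\fv$, all elements of $E+\fv$ are conjugate to it, and $\fv$ is the sum of the eigenspaces of $\ad E$ with positive eigenvalues \cite{CS}.
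\item[(L5)] Every nilpotent element $X\ne0$ of $\fs$ lies in an $\mathfrak{sl}_2$-triple $(X,H,Y)$. Any $H\in[X,\fs]$ with $[H,X]=2X$ occurs in such a triple \cite[VIII, \S11]{Bo}.
\end{enumerate}

\section{Reduction to polynomial vector fields}\label{reduction}

\begin{lemma}\label{moves}
Let $S$ and $\tilde S$ be given by \eqref{strip} and \eqref{half}. Then \eqref{unfold} maps $T_S$ onto $T_{\tilde S}$, and $S$ is unruled if and only if $\tilde S$ is. The dimension of the space of real linear forms bounded on the base drops by one in passing from $S$ to $\tilde S$.
\end{lemma}

\begin{proof}
If $w$ is the image of $z$, then $\Im w_1=e^{x_1}\sin y_1$ and $\Im w''=y''+mx_1$. This gives the first claim.

Both bases are parametrized by $y_1$ and a point of $S_0$. On a line contained in either base, $y_1$ is constant, so these lines correspond to the lines in $S_0$. In both cases the part of the base over an open set $U\subset S_0$ lies in a hyperplane exactly when some nonzero linear form on $\RR^{n-1}$ vanishes on $m$ and is constant on $U$. This gives the second claim.

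A form $ay_1+\ell(y'')$ is bounded on $S$ if and only if $\ell(m)=0$ and $\ell$ is bounded on $S_0$. On $\tilde S$ one needs $a=0$ in addition.
\end{proof}

For the rest of this section $S$ is unruled, $M=T_S$, and $\fg=\fg(M)$ is finite-dimensional. The absence of lines is used through the following lemma.

\begin{lemma}\label{straight}
If $\xi\in\fg$ and $D\xi\cdot\xi\equiv0$, then $\xi\in\fa$.
\end{lemma}

\begin{proof}
The orbits of $\xi$ are $t\mapsto z+t\xi(z)$. They are complete, so their imaginary parts are points or whole lines in $S$. Thus $\xi$ is real on $T_U$, where $U\subset S$ is the open set from the definition of an unruled base.

An entire function $f$ that is real on $T_U$ is constant. Indeed, for $y\in U$ and $e\in T_yS$ both $\partial_ef$ and $i\partial_ef$ are real on $\RR^n+iy$. Hence $\partial_ef\equiv0$, and such vectors $e$ span $\RR^n$.
\end{proof}

In particular, constant fields in $\fg$ are real. By differentiation, so is the part of top degree of any polynomial field in $\fg$.

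We also need the following fact about tubes in the $\omega$-plane.

\begin{lemma}\label{plane}
Let $\varphi\not\equiv0$ be an entire function, and let $I\subset\RR$ be a set with nonempty interior. Suppose that all solutions of $\dot\omega=\varphi(\omega)$ starting in $\RR+iI$ exist for all real times and remain in $\RR+iI$. Let $I_0$ be a component of the interior of $I$. If $I_0$ is unbounded, then $\varphi$ is a polynomial. If $I_0=(0,L)$, then $\varphi$ is a real linear combination of $1$ and $e^{\pm\pi\omega/L}$.
\end{lemma}

\begin{proof}
The flow consists of open maps, so it preserves $\RR+iI_0$. Complete holomorphic fields on $\CC$ are affine, and those on the upper half-plane are real polynomials of degree at most two. The strip is mapped onto the half-plane by $e^{\pi\omega/L}$.
\end{proof}

\begin{proposition}\label{poly}
If $S$ is reduced, then $\fg$ consists of polynomial vector fields.
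\end{proposition}

\begin{proof}
Let $\lambda\ne0$ be a weight and $\xi_c$ the fields \eqref{xic}. We show that $\lambda$ is real and that $S$ splits off a strip. The proposition then follows from Lemma \ref{exp}.

\smallskip\noindent{\bf Case 1:} $\lambda=\gamma\ell$, where $\ell$ is a real form and $\gamma\notin\RR$. Under $\omega=\ell(z)$, the field $\xi_1$ projects to $\ell(v)e^{\gamma\omega}+\ell(u)e^{\bar\gamma\omega}$. The set $\ell(S)$ has interior points, so Lemma \ref{plane} gives $\ell(v)=\ell(u)=0$. Then $D\xi_1\cdot\xi_1=0$, contradicting Lemma \ref{straight}.

\smallskip\noindent{\bf Case 2:} $\lambda$ and $\bar\lambda$ are linearly independent. We have $-\tau\xi_1=e^{-\bar\lambda}\bar v+e^{-\lambda}\bar u$. By Case 1, $\lambda-\bar\lambda$ is not a weight, so the corresponding term of $[\xi_1,\tau\xi_1]$ vanishes:
$$
\bar\lambda(v)\,\bar v+\lambda(\bar v)\,v=0.
$$
Apply $\lambda$, and note that $\lambda(\bar v)$ is the conjugate of $\bar\lambda(v)$. Together with the same argument for $u$, this gives
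\begin{equation}\label{dich}
\bar\lambda(v)\cdot(\lambda+\bar\lambda)(v)=0,\qquad \lambda(u)\cdot(\lambda+\bar\lambda)(u)=0.
\end{equation}

If $\lambda(u)=0$, the derivative of $e^{-\lambda}$ along $\xi_c$ is the constant $-c\lambda(v)$. Since $\xi_c$ is complete for all $c$ and $e^{-\lambda}$ has no zeros, we get $\lambda(v)=0$. In the same way $\bar\lambda(v)=0$ implies $\bar\lambda(u)=0$. With \eqref{dich} we obtain
$$
\lambda(u)=0\ \Rightarrow\ \lambda(v)=0\ \Rightarrow\ \bar\lambda(v)=0\ \Rightarrow\ \bar\lambda(u)=0\ \Rightarrow\ \lambda(u)=0.
$$
By Lemma \ref{straight} these four numbers do not all vanish, so none of them does.

Write $\lambda=\ell_1+i\ell_2$ with real forms $\ell_1,\ell_2$. By \eqref{dich}, $\ell_1(u)=\ell_1(v)=0$, whereas $\ell_2(u),\ell_2(v)\ne0$. So $\ell_1$ is constant along the orbits of $\xi_1$, and $\omega=\ell_2(z)$ satisfies
$$
\dot\omega=e^{\ell_1(z)}\bigl(\ell_2(v)e^{i\omega}+\ell_2(u)e^{-i\omega}\bigr).
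$$
The right-hand side is a nonconstant entire function of $z$. By the proof of Lemma \ref{straight}, it is non-real at some $z^0\in M$. The image under $\ell_2$ of $M\cap\{\ell_1=\ell_1(z^0)\}$ has the form $\RR+iI$ and is invariant under the flow. The orbit of $z^0$ shows that $I$ has interior points. This contradicts Lemma \ref{plane}.

\smallskip\noindent{\bf Case 3:} $\lambda$ is real. Then $\fg$ contains a field $\xi=e^{\lambda}v$ with $v\neq 0$, and $\lambda(v)\ne0$ by Lemma \ref{straight}. By Lemma \ref{plane}, after a translation the interior of the interval $\lambda(S)$ is $(0,\pi)$ and $\lambda(v)$ is real. The endpoints are not in $\lambda(S)$, because the flow blows up on the boundary of the strip.

After scaling $v$ and making a real linear change of coordinates, $\lambda(z)=z_1$ and $v=(1,im)$ with $m\in\RR^{n-1}$. Along the orbits of $\xi$,
$$
\dot y_1=e^{x_1}\sin y_1,\qquad \dot y''=m\,e^{x_1}\cos y_1,
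$$
so $y''-m\log\sin y_1$ is constant. Since $e^{-z_1}$ runs through a whole horizontal line, $y_1$ takes all values in $(0,\pi)$ on each orbit. Hence $S$ has the form \eqref{strip}, where $S_0$ is its transversal section by $\{y_1=\pi/2\}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{global}

In this section $S$ is unruled and reduced, $M=T_S$, and $\fg=\fg(M)$ is finite-dimensional. By Proposition \ref{poly}, all fields in $\fg$ are polynomial and $\fa$ is a nil subalgebra.

\begin{lemma}\label{affine}
Let $\fu\subset\fg$ be a nilpotent $\tau$-invariant subalgebra containing $\fa$. Then all fields in $\fu$ are affine. Consequently, $\fa$ is an ideal of $\fu$ and coincides with its odd part.
\end{lemma}

\begin{proof}
Suppose not, and let $\fr$ be the last term of the derived series of $\fu$ that contains a non-affine field. It is a $\tau$-invariant ideal of $\fu$. Differentiating and taking the odd part, we find in $\fr$ a field
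$$
\kappa=\tfrac12Q(z,z)+iBz+c,
$$
where $Q\ne0$ is a symmetric bilinear map and $Q,B,c$ are real. For $e\in\fa$, the field $X_e:=\partial_e\kappa=Q(e,z)+iBe$ lies in $\fr$, so $[\kappa,X_e]$ is affine.

The vanishing of the quadratic part of $[\kappa,X_e]$ reads
$$
Q(e,Q(z,w))=Q(z,Q(e,w))+Q(w,Q(e,z)).
$$
Thus each of these three terms is the sum of the other two, whence
\begin{equation}\label{cube}
Q(e,Q(z,w))\equiv0.
\end{equation}
The linear part of $[\kappa,X_e]$ is imaginary, so it vanishes by Lemma \ref{straight}. Computing the constant part, we get
\begin{equation}\label{adsq}
(\ad\kappa)^2e=-[\kappa,X_e]=-B^2e-Q(e,c).
\end{equation}

Let $N:=\{e\in\RR^n\mid Q(e,\cdot)=0\}$. This is a proper subspace, and by \eqref{cube} it contains $Q(e,c)$ for all $e$. For $e\in N$ the constant field $X_e=iBe$ is real, so $BN=0$. Since $\fu$ is nilpotent, \eqref{adsq} shows that $B$ is nilpotent on $\RR^n/N$.

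Choose $e\notin N$ with $Be\in N$. Then $X_e$ is not constant, but
$$
DX_e\cdot X_e=Q(e,Q(e,z))+iQ(e,Be)=0.
$$
This contradicts Lemma \ref{straight}. The last assertion follows because affine fields in $\fg$ have real linear parts.
\end{proof}

Put
$$
\fd:=\{\xi\in\fg\mid \dv\xi\text{ is constant}\}.
$$
This is a $\tau$-invariant subalgebra containing $\fa$, and the divergence vanishes on $[\fd,\fd]$.

\begin{proposition}\label{nilradical}
The algebra $\fa$ is contained in the nilradical $\fn$ of $\fd$ and is an ideal of $\fn$.
\end{proposition}

\begin{proof}
By Lemma \ref{affine}, it suffices to prove the inclusion. We apply (L1)--(L5) to $\fl=\fd$. Choose a $\tau$-invariant Levi subalgebra $\fs$, and let $\fu$ be maximal among the $\tau$-invariant nil subalgebras of $\fd$ that contain $\fa$. By (L1), $\fu=\fv+\fn$ with $\fv=\fu\cap\fs$. By Lemma \ref{affine}, $\fa$ is the odd part of $\fu$. Therefore
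\begin{equation}\label{norm}
\text{every even element of $\fs$ that normalizes $\fv$ also normalizes $\fa$.}
\end{equation}

Let $\bar\fa\subset\fv$ be the projection of $\fa$, and suppose that $\bar\fa\ne0$. By the maximality of $\fu$, (L4) applies to $\fv$. Let $E$ be the grading element. Since $\tau E\in E+\fv$, we may replace $E$ by $(E+\tau E)/2$ and assume that it is even. By \eqref{norm}, $\bar\fa$ is invariant under $\ad E$, so it contains an eigenvector $X$. This element is odd and nilpotent.

Include $X$ in an $\mathfrak{sl}_2$-triple $(X,H,Y)$ in $\fs$. The even part of the component of $H$ in $\ker\ad E$ again satisfies the conditions in (L5). We may thus assume that $H$ is even and commutes with $E$. By \eqref{norm}, $H$ normalizes $\fa$. So $H$ is an affine field, and since $H\in\fs\subset[\fd,\fd]$,
\begin{equation}\label{trace}
\tr(\ad H|_{\fa})=-\dv H=0.
\end{equation}

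On the other hand, take a composition series of the $\fd$-module $\fd$. The nilradical acts trivially on its factors. An eigenvector $b\in\fa$ of $\ad H$ defines a nonzero vector in one of these factors. Since $\fa$ is abelian and contains an element of $X+\fn$, this vector is annihilated by $X$. It is therefore a highest weight vector for the triple, and its eigenvalue is nonnegative.

So $\ad H$ is diagonalizable on $\fa$ with nonnegative eigenvalues. The eigenvalue $2$ occurs, because it occurs on the quotient $\bar\fa$. This contradicts \eqref{trace}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{moves} it suffices to consider a CR-diffeomorphism $F:M\to M'=T_{S'}$, where $S$ and $S'$ are both reduced, and to prove that they are affinely equivalent. We identify $\fg(M')$ with $\fg$ by means of $F$ and use the notation $\fa'$, $P$ of Lemma \ref{frame}.

\smallskip\noindent{\bf Step 1.} {\it We may assume that $\fa$ and $\fa'$ normalize each other.}

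Both are nil subalgebras of $\fg$, by Proposition \ref{poly}. By (L1) and (L2), after composing $F$ with an automorphism of $M$, they lie in a common nil subalgebra $\fu$.

Every $\xi\in\fu$ has zero divergence. To see this, fix $z^0\in\CC^n$. The field $\xi-\xi(z^0)$ lies in $\fu+i\fu$, so by Engel's theorem it acts nilpotently on $\fg+i\fg$. On the quotient by the fields vanishing at $z^0$, which is $\CC^n$, it acts as $-D\xi(z^0)$. Hence $\tr D\xi(z^0)=0$.

The fields of $\fa'$ thus preserve both $dz_1\wedge\dots\wedge dz_n$ and its pull-back under $F$. It follows that the Jacobian $1/\det P$ of $F$ is constant. So the divergence of a field is the same whether it is computed on $M$ or on $M'$, and the two tubes define the same subalgebra $\fd$. By Proposition \ref{nilradical}, both $\fa$ and $\fa'$ are ideals of its nilradical. In particular,
\begin{equation}\label{W}
[\fa,\fa']\subset W:=\fa\cap\fa'.
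\end{equation}

\smallskip\noindent{\bf Step 2.} {\it The form of $\fa'$ and of $S$.}

Choose a decomposition $\RR^n=U\oplus W$, and write $z=(z',z'')$ and $y=(y',y'')$ accordingly. By \eqref{W}, each $\xi\in\fa'$ is affine, and its linear part is real and has values in $W$. This linear part vanishes on $W$, since $\fa'$ is abelian. So the $z'$-component of $\xi$ is a constant $u(\xi)\in U\otimes\CC$. By Lemma \ref{frame}, the map $\xi\mapsto u(\xi)$ identifies $\fa'/W$ with a real form $U'$ of $U\otimes\CC$.

If $u(\xi)$ is real, Lemma \ref{straight} applied to $\xi-u(\xi)$ gives $\xi\in\fa\cap\fa'=W$. Hence $U'\cap U=0$. It follows that $U'=(J+i)U$ for a real endomorphism $J$ of $U$ such that $J+i$ is invertible. Thus $\fa'$ is spanned by $W$ and by fields
$$
\eta_e=\bigl((J+i)e,\ \Phi(e,z')+c(e)\bigr),\qquad e\in U.
$$
Here $\Phi:U\times U\to W$ is bilinear and $c:U\to W\otimes\CC$ is linear. We extend both complex linearly.

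The imaginary and real parts of the relation $[\eta_e,\eta_f]=0$ are
\begin{equation}\label{sym}
\Phi(e,f)=\Phi(f,e),\qquad \Phi(e,Jf)=\Phi(f,Je).
\end{equation}
The field $\eta_e$ projects to the complete field $(e,\Phi(e,y')+\Im c(e))$ on $S$. Therefore, with $S_0:=\{y''\mid(0,y'')\in S\}$,
\begin{equation}\label{S}
S=\bigl\{y\mid y''-\tfrac12\Phi(y',y')-\Im c(y')\in S_0\bigr\}.
\end{equation}

\smallskip\noindent{\bf Step 3.} {\it Comparison of the bases.}

Consider the polynomial automorphism
$$
\Psi(z',z'')=\bigl((J+i)z',\ z''+\tfrac12\Phi(z',(J+i)z')+c(z')\bigr)
$$
of $\CC^n$. By \eqref{sym} it takes $\fa$ to $\fa'$. Hence $\Psi^{-1}(M)$ is a tube, and $F\circ\Psi$ is a map of the form \eqref{aff}. We have
$$
\Im\Psi(iy)=\bigl(Jy',\ y''-\tfrac12\Phi(y',y')+\Re c(y')\bigr).
$$
By \eqref{sym} and \eqref{S}, the base $S'$ is therefore affinely equivalent to
\begin{equation}\label{Sprime}
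\bigl\{y\mid y''-\tfrac12\Phi((1+J^2)y',y')+\Re c(y')-\Im c(Jy')\in S_0\bigr\}.
\end{equation}

The spectrum of $J$ is invariant under conjugation and does not contain $\pm i$. Since $1+t^2>0$ for real $t$, there is a holomorphic branch of $\sqrt{1+t^2}$ near the spectrum that commutes with conjugation. It yields an invertible operator $R$ which is a real polynomial in $J$ and satisfies $R^2=1+J^2$. By \eqref{sym},
$$
\Phi((1+J^2)y',y')=\Phi(Ry',Ry').
$$
Thus \eqref{S} and \eqref{Sprime} are both affinely equivalent to $\{y''-\frac12\Phi(y',y')\in S_0\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $S$ lies in a hyperplane $y_n=\mathrm{const}$, then $\fg(T_S)$ contains the fields $f(x_n)\partial/\partial x_n$ for all compactly supported smooth $f$, and so is infinite-dimensional. A line in $S$ gives a complex line in $T_S$. Hence a tube with no entire curves and with finite-dimensional $\fg$ has an unruled base. Both conditions are CR-invariant, and both hold for hyperbolic domains. So in these cases (i) follows from Theorem \ref{main}.

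A pseudoconvex tube domain has a convex base. Up to affine equivalence it is $\CC^k\times T_C$, where $C$ is convex and contains no line, so that $T_C$ is hyperbolic. The fibers $\CC^k$ are the classes of points at Kobayashi pseudodistance zero. Thus two such domains are biholomorphic if and only if their factors $T_C$ are. The reductions of $\RR^k\times C$ are the products of $\RR^k$ with the reductions of $C$, and (i) follows.

If $S$ splits off a strip or a half-line, then the unfolding or its inverse changes the affine class, by Lemma \ref{moves}. If it splits off neither, then $S$ is reduced and is not the result of an unfolding. Now (ii) follows from (i).
\end{proof}

\section{Proof of Theorem \ref{cones}}\label{localproof}

Let $M=T_S$ and $p=x^0+iy^0\in M$, and assume that $\fg:=\aut(M,p)$ is finite-dimensional. In this section tangency refers to the germ of $S$ at $y^0$. No nonzero constant vector $v$ is tangent to $S$, since otherwise $fv\in\fg$ for every holomorphic function $f$. So again the constant fields in $\fg$, and the parts of top degree of polynomial fields in $\fg$, are real.

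Let $\fh$ be the Lie algebra of affine vector fields on $\RR^n$ tangent to $S$. An element of $\fh$ is determined by its linear part. We need two notions from the affine geometry of $S$.

\begin{itemize}
\item An {\it exponential field} is a field $e^{\mu(y)}v-v'$ with values in $T_yS\otimes\CC$ along $S$. Here $\mu\ne0$ is a complex linear form, and $v,v'\in\CC^n$ are not both zero.
\item A {\it product} is a linear map $\RR^n\to\fh$ of the form $e\mapsto X_e$, $X_e(y)=Q(e,y)+Be$, with $Q$ symmetric.
\end{itemize}

\begin{theorem}\label{local}
Suppose that $\dim\aut(M,p)<\infty$.
\begin{enumerate}
\item[(i)] All CR-equivalences of $(M,p)$ with germs of tubes are affine if and only if $S$ has no exponential field and no nonzero product.
\item[(ii)] Suppose that $S$ has no exponential field and that the fields $X_e$ of all products have a common zero in $\RR^n$. Then $(M,p)$ is affinely rigid.
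\end{enumerate}
\end{theorem}

\begin{proof}
For the fields \eqref{xic} we have
$$
\Im\xi_c(z)=\Im\Bigl(c\,e^{\lambda(\bar z)}\bigl(e^{2i\lambda(y)}v-\bar u\bigr)\Bigr).
$$
So by Lemma \ref{exp}, $S$ has no exponential field exactly when $\fg$ is polynomial. A product gives the field $\frac12Q(z,z)+iBz\in\fg$, whose imaginary part is $X_x(y)$. Conversely, a field $\frac12Q(z,z)+Cz+c\in\fg$ gives, by differentiation, the product $Q(e,y)+(\Im C)e$. The flow of a non-affine element of $\fg$ contains non-affine CR-equivalences of germs. This proves necessity in (i).

Now assume the hypotheses of (ii), and move the common zero to the origin. Let $F$ be a CR-equivalence of $(M,p)$ with a germ of a tube, and let $\xi_j$, $P$ be as in Lemma \ref{frame}.

\smallskip\noindent{\bf Step 1.} {\it The structure of $\fg$.}

Let $\fk\subset\fh$ be the span of the fields $X_e$ of all products. They are linear, so $\fk\subset\mathfrak{gl}_n(\RR)$. If $Y\in\fh$ has linear part $A$, then $e\mapsto[Y,X_e]+X_{Ae}$ is again a product. Hence $\fk$ is a Lie algebra.

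Let $\fp$ be the Lie algebra of real polynomial fields $R$ with $DR(x)\in\fk$ for all $x\in\RR^n$. It is invariant under real translations and dilations. For $R\in\fp$,
\begin{equation}\label{int}
\Im R(x+iy)=\Bigl(\int_0^1\Re DR(x+iry)\,dr\Bigr)y,
\end{equation}
and the matrix in parentheses belongs to $\fk$. Thus $\fp\subset\fg$, and in particular the degrees of the fields in $\fp$ are bounded.

If $\xi\in\fg$ has degree $d\ge2$, its derivatives of order $d-2$ give products, so its part of top degree lies in $\fp$. By induction, every element of $\fg$ is the sum of an element of $\fp$ and an affine element of $\fg$.

\smallskip\noindent{\bf Step 2.} {\it The fields $\xi_j$ lie in $\fp$.}

For $e\in\CC^n$, let $\Gamma(e,\cdot)$ be the differential at $p$ of the field $P(z)P(p)^{-1}e$. These fields commute, so $\Gamma$ is symmetric. By Step 1, $\Gamma(e,\cdot)$ is the linear part of an element of $\fh\otimes\CC$. The real and imaginary parts of $\Gamma$ therefore define products, and so $D\xi_j(p)\in\fk\otimes\CC$.

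Write $\xi_j=R+Az+c$ with $R\in\fp$ and $A$ real. Then $A\in\fk$. Hence the constant $c$ lies in $\fg$ and is real, and $\xi_j\in\fp$.

If there is no nonzero product, then $\fp=\fa$ and $F$ is affine. This completes the proof of (i). In general, $P$ is a matrix of real polynomials.

\smallskip\noindent{\bf Step 3.} {\it There is $s\in\RR^n$ such that $\det P$ has no zeros on the segment $[s,p]$.}

Let $f$ be an irreducible factor of $\det P$. Then $f(p)\neq0$, and $f(x+ity^0)$ is an irreducible polynomial in $(x,t)$.

Suppose that it is not proportional to its conjugate $\bar f(x-ity^0)$. Then its zeros in $\RR^{n+1}$ form a set of dimension at most $n-1$. The points $s$ for which $f$ vanishes somewhere on $[s,p]$ lie in the image of this set under $(x,t)\mapsto(x-tx^0)/(1-t)$, $t\neq1$. So they form a set of measure zero.

Suppose instead that the two polynomials are proportional. Setting $t=0$ to find the factor, we get $f(x+ity^0)\equiv f(x-ity^0)$. So $f$ is constant in the direction $y^0$, and $f(x^0)=f(p)\ne0$. Then $f$ has no zeros on $[s,p]$ for $s$ near $x^0$.

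Hence almost every $s$ near $x^0$ has the required property.

\smallskip\noindent{\bf Step 4.} {\it Deformation to the identity.}

Let $\Omega$ be a convex neighborhood of $[s,p]$ on which $\det P\ne0$. Since the $\xi_j$ commute, there is a holomorphic map $G:\Omega\to\CC^n$ with $G(s)=s$ and $DG=P(s)P^{-1}$. Near $p$ we have $F=P(s)^{-1}G+\mathrm{const}$, where $P(s)$ is real. So it suffices to show that $G(M,p)$ is affinely equivalent to $(M,p)$.

The germ of $G$ at $s$ is real, is tangent to the identity, and pulls back $\fa$ into $\fp$. Consider any germ with these three properties, and write it as $\mathrm{id}+Y_k+\cdots$, where $Y_k$ is homogeneous of degree $k\ge2$ in $z-s$. The pull-back of $e\in\fa$ is $e-\partial_eY_k+\cdots$. Hence $\partial_eY_k\in\fp$ for all $e$, and $Y_k\in\fp$ by Euler's identity. Composition on the right with the flow $\exp(-Y_k)$ removes the term $Y_k$ and preserves the three properties. As the degrees in $\fp$ are bounded, this process terminates. So near $s$
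$$
G=\exp Y_d\circ\dots\circ\exp Y_2,
$$
where $Y_k\in\fp$ is homogeneous of degree $k$ in $z-s$.

For $0<t\le1$ and $z\in\Omega$ put
$$
G_t(z):=s+t^{-1}\bigl(G(s+t(z-s))-s\bigr),\qquad G_0:=\mathrm{id}.
$$
Near $s$, the map $G_t$ is the composition of the flows $\exp(t^{k-1}Y_k)$. Therefore $\partial_tG_t=Z_t\circ G_t$, where $Z_t\in\fp$ depends polynomially on $t$. By analytic continuation this identity holds on $\Omega$.

By \eqref{int}, the vector $y(t)=\Im G_t(z)$ satisfies a linear equation $\dot y=A_t(z)y$, where $A_t(z)\in\fk$ depends smoothly on $(t,z)$. Let $K\subset\GL_n(\RR)$ be the connected Lie subgroup with Lie algebra $\fk$. Integrating the equation in $K$, we obtain a smooth map $h:\Omega\to K$ with
$$
\Im G(z)=h(z)\Im z.
$$

For $z\in M$ near $p$, the element $h(p)^{-1}h(z)$ is the exponential of a small element of $\fk\subset\fh$. It therefore takes $\Im z$ to a point of $S$ near $y^0$. Thus $G$ maps $(M,p)$ into the germ at $G(p)$ of the tube over $h(p)S$, and by a dimension count onto it. Since $\Im G(p)=h(p)y^0$, this germ is affinely equivalent to $(M,p)$.
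\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}]
The Euler field $z$ belongs to $\fg$. Repeated brackets with it raise the degree of the polynomial coefficient of $e^{\lambda}$ indefinitely when $\lambda\neq0$. So $\fg$ has no nonzero weights, and $S$ has no exponential field.

If $Ay+b\in\fh$, then its bracket with the Euler field shows that $b$ is tangent to $S$, whence $b=0$. Thus all fields in $\fh$ vanish at the origin, and Theorem \ref{local}(ii) applies.
\end{proof}

\begin{remark}
The common zero cannot be dispensed with in Theorem \ref{local}(ii). The parabola $y_2=y_1^2$ has no exponential field, and it has a product whose nonzero values are the multiples of the nowhere vanishing field $(1,2y_1)$. The tube over it is locally CR-equivalent to the tube over $y_2=\log y_1$ (see \cite{DY}). Both curves are reduced and unruled, so this example also shows that Theorem \ref{main} is a global statement.
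\end{remark}

\begin{remark}
Some cases of $(*)$ are not settled here. The condition in Theorem \ref{local}(ii) is only shown to be sufficient. Theorem \ref{main} does not cover ruled bases, for which the answer must include the classification of Gorenstein algebras (see \cite{FK3}). We also do not know whether $\dim\fg(T_S)<\infty$ holds for every domain $S$ that contains no line.
\end{remark}

\begin{thebibliography}{KS22}

\bibitem[BER]{BER} Baouendi, M. S., Ebenfelt, P. and Rothschild, L. P., {\it Real Submanifolds in Complex Space and Their Mappings}, Princeton University Press, 1999.

\bibitem[BT]{BT} Borel, A. and Tits, J., \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I, {\it Invent. Math.} {\bf 12} (1971), 95--104.

\bibitem[Bo]{Bo} Bourbaki, N., {\it Lie Groups and Lie Algebras, Chapters 7--9}, Springer, 2005.

\bibitem[\v CS]{CS} \v Cap, A. and Slov\'ak, J., {\it Parabolic Geometries I}, American Mathematical Society, 2009.

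\bibitem[DY]{DY} Dadok, J. and Yang, P., Automorphisms of tube domains and spherical hypersurfaces, {\it Amer. J. Math.} {\bf 107} (1985), 999--1013.

\bibitem[FK1]{FK1} Fels, G. and Kaup, W., Classification of Levi degenerate homogeneous CR-manifolds in dimension 5, {\it Acta Math.} {\bf 201} (2008), 1--82.

\bibitem[FK2]{FK2} Fels, G. and Kaup, W., Local tube realizations of CR-manifolds and maximal Abelian subalgebras, {\it Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} {\bf 10} (2011), 99--128.

\bibitem[FK3]{FK3} Fels, G. and Kaup, W., Classification of commutative algebras and tube realizations of hyperquadrics, arXiv:0906.5549.

\bibitem[FH]{FH} Fu, B. and Hwang, J.-M., Uniqueness of equivariant compactifications of $\CC^n$ by a Fano manifold of Picard number 1, {\it Math. Res. Lett.} {\bf 21} (2014), 121--125.

\bibitem[I1]{I1} Isaev, A., {\it Spherical Tube Hypersurfaces}, Lecture Notes in Mathematics {\bf 2020}, Springer, 2011.

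\bibitem[I2]{I2} Isaev, A., Affine rigidity of Levi degenerate tube hypersurfaces, {\it J. Differential Geom.} {\bf 104} (2016), 111--141.

\bibitem[IZ]{IZ} Isaev, A. and Zaitsev, D., Reduction of five-dimensional uniformly Levi degenerate CR structures to absolute parallelisms, {\it J. Geom. Anal.} {\bf 23} (2013), 1571--1605.

\bibitem[KZ]{KZ} Kim, S.-Y. and Zaitsev, D., Equivalence and embedding problems for CR-structures of any codimension, {\it Topology} {\bf 44} (2005), 557--584.

\bibitem[Ko]{Ko} Kobayashi, S., {\it Hyperbolic Complex Spaces}, Springer, 1998.

\bibitem[KrS]{KrS} Kruglikov, B. and Santi, A., On 3-nondegenerate CR manifolds in dimension 7 (I): the transitive case, arXiv:2302.04513.

\bibitem[KS1]{KS1} Kruzhilin, N. G. and Soldatkin, P. A., Affine and holomorphic equivalence of tube domains in $\CC^2$, {\it Math. Notes} {\bf 75} (2004), 623--634.

\bibitem[KS2]{KS2} Kruzhilin, N. G. and Soldatkin, P. A., Holomorphic equivalence of tube domains in $\CC^2$, {\it Proc. Steklov Inst. Math.} {\bf 253} (2006), 90--99.

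\bibitem[Ma]{Ma} Matsushima, Y., On tube domains, in {\it Symmetric Spaces}, Pure and Appl. Math. {\bf 8}, Dekker, 1972, pp. 255--270.

\bibitem[Mo]{Mo} Mostow, G. D., Fully reducible subgroups of algebraic groups, {\it Amer. J. Math.} {\bf 78} (1956), 200--221.

\bibitem[P]{P} Palais, R. S., A global formulation of the Lie theory of transformation groups, {\it Mem. Amer. Math. Soc.} {\bf 22} (1957).

\bibitem[Sh1]{Sh1} Shimizu, S., Automorphisms and equivalence of tube domains with bounded base, {\it Math. Ann.} {\bf 315} (1999), 295--320.

\bibitem[Sh2]{Sh2} Shimizu, S., Automorphisms of tube domains, {\it Amer. J. Math.} {\bf 122} (2000), 1289--1308.

\bibitem[Sh3]{Sh3} Shimizu, S., Prolongation of holomorphic vector fields on a tube domain, {\it Tohoku Math. J. (2)} {\bf 65} (2013), 495--514.

\bibitem[Sh4]{Sh4} Shimizu, S., Structure and equivalence of a class of tube domains with solvable groups of automorphisms, in {\it Geometric Complex Analysis}, Springer, 2018.

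\bibitem[T]{T} Treves, F., {\it Hypo-Analytic Structures: Local Theory}, Princeton University Press, 1992.

\bibitem[Y]{Y} Yang, P., Automorphisms of tube domains, {\it Amer. J. Math.} {\bf 104} (1982), 1005--1024.

\end{thebibliography}
\end{document}
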